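\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HFL}{\widehat{\mathrm{HFL}}}

\title{Algebraic Links, Periodic Orbits and Link Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that link Floer homology detects the link of every plane curve singularity with a smooth branch. In particular, every algebraic link is detected once a suitable unknot is added to it. There is no restriction on the number of branches or of Puiseux pairs, and the hypothesis of a smooth branch cannot be dropped. The proof recovers the embedded resolution of the singularity from link Floer homology, one blow-up at a time.
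\end{abstract}

\maketitle

\section{Introduction}

Link Floer homology, defined by Ozsv\'ath-Szab\'o~\cite{OSlink}, determines the Thurston norm of a link exterior~\cite{OSnorm}. It therefore sees annuli that are homologically non-trivial. Binns-Dey~\cite{BD} exploited this to study when a link with the Floer homology of a cable must itself be a cable, and showed in particular that the torus links $T(n,nm)$ are detected. Most of the annuli and tori in the exterior of an iterated cable are separating, however, and the Thurston norm does not see them directly. In this paper we find all of them for a large class of iterated cables. Recall that an \emph{algebraic link} is the link of a reduced plane curve singularity, and that its unknotted components correspond to the smooth branches.

Our main theorem is the following:

\newtheorem*{main}{Theorem~\ref{main}}
\begin{main}
Let $L$ be an algebraic link and let $L'$ be a link in $S^3$ with $\HFL(L')\cong\HFL(L)$. If either link has an unknotted component, then $L'$ is isotopic to $L$.
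\end{main}

Nothing is assumed about the geometry of $L'$. That the Alexander polynomial distinguishes algebraic links \emph{from one another} is classical~\cite{Yamamoto}, and the link Floer homology of algebraic links was computed by Gorsky-N\'emethi~\cite{GN}. The content of Theorem~\ref{main} is that no other link, hyperbolic or otherwise, has the same homology.

Adding a line to an arbitrary singularity gives a statement about braids. The \emph{augmented closure} of a braid is the union of its closure and its axis.

\newtheorem*{braids}{Corollary~\ref{braids}}
\begin{braids}
Let $\beta$ be the braid traced by the roots of a reduced Weierstrass polynomial $f(x,y)$ as $x$ runs around a small circle. If the augmented closures of $\beta$ and $\beta'$ have isomorphic link Floer homology, with the gradings of the axes corresponding, then $\beta'$ is conjugate to $\beta$.
\end{braids}

Some hypothesis is needed in Theorem~\ref{main}. The algebraic knot $T(3,4)$ has the same knot Floer homology as the $(2,3)$-cable of $T(2,3)$~\cite{HW}. By the computation of Gorsky-Hom~\cite{GH}, the algebraic link $T(3n,4n)$ then has the same link Floer homology as the $(n,12n)$-cable of that cable, for every $n$. Our methods do not decide which algebraic links without an unknotted component are detected. In particular they do not settle the case of the knots $T(2,2g+1)$ with $g\geq 3$.

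Several special cases of Theorem~\ref{main} were known. These include $T(2,2n)$ and $T(n,n)$, due to Binns-Martin~\cite{BM}, the links $T(n,nm)$ and the augmented closures of positive $2$-braids, due to Binns-Dey~\cite{BD}, and a $3$-braid example of Binns~\cite{Binns}. For other detection results for braids and related links see~\cite{BG,BDclasp}. The algebraic links previously known to be detected have, as far as we know, at most two Seifert pieces in their exteriors. In Theorem~\ref{main} the JSJ decomposition can be arbitrarily large.

The proof relates link Floer homology to periodic orbits. Ni~\cite{Ni} and Ghiggini-Spano~\cite{GS} showed that the next-to-top knot Floer homology of a fibered knot counts fixed points of the monodromy, and fixed points are central to the detection of $T(2,5)$~\cite{BHS,FRW}. Lower gradings are generated by orbits of higher period, by work of Colin-Ghiggini-Honda~\cite{CGH}, but there the generators can cancel. Our observation is that the orbits belonging to the next exceptional curve in a resolution are fixed points of a different fibration, defined only on the part of the exterior that is still unresolved. They can therefore be read off from link Floer homology, however large their period. We then turn their linking numbers into a Seifert piece using transverse foliations. These originate with Le Calvez~\cite{LeCalvez}, and we use the smooth version due to Connery-Grigg~\cite{CG}.

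The paper is organized as follows. Section~\ref{background} collects the results we use. In Section~\ref{linking} we recover the linking numbers of $L'$. In Section~\ref{algebraic} we reduce Theorem~\ref{main} to a statement about a single blow-up, which we prove in Sections~\ref{orbits} and~\ref{foliations}.

\section{Preliminaries on Floer homology, flows and resolutions}\label{background}

Links are oriented and ordered, coefficients are in $\Z/2$, and isomorphisms of link Floer homology preserve the Maslov grading and each Alexander grading. We write $X(L)$ for the exterior of $L$, identify the homology groups of different exteriors using meridians, and write $\|\cdot\|$ for the Thurston norm.

The group $\HFL(L)$ is the sutured Floer homology of $X(L)$ with meridional sutures~\cite{Juhasz}. It determines the multivariable Alexander polynomial~\cite{OSlink}. Its dimensions in the Alexander gradings are unchanged by mirroring, and determine the Thurston norm when there are no split unknotted components~\cite[Theorem 1.1]{OSnorm}. If $L$ is a non-split $n$-component link with an unknotted component $A$, then $L-A$ is a closed braid with axis $A$ exactly when $\HFL(L)$ has dimension $2^{n-1}$ in the top grading associated to $A$~\cite[Proposition 1]{Martin}.

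\subsection*{Flows}
Let $M\subset S^3$ be a compact connected submanifold bounded by tori. Call a smooth volume-preserving flow on $M$ \emph{admissible} if some closed $1$-form $\theta$ is positive on it, and if near each boundary torus $T$ it is linear on the tori parallel to $T$, with strictly monotone slope which is rational on $T$. Choose a closed orbit $h_T$ in each $T$. An \emph{orbit set} is a finite formal product of interior closed orbits and the $h_T$, in which each hyperbolic orbit and each $h_T$ appears at most once. The form $\theta$ bounds the length of orbit sets in a given homology class. We consider finitely many classes at a time, so only orbits below a fixed length matter, and we assume the interior ones are non-degenerate.

\begin{proposition}\label{ech}
Take an admissible flow on $X(L)$ whose boundary orbits are meridians. For $\xi\in H_1(X(L))$ there is a chain complex $C(\xi)$, with basis the orbit sets in the class $\xi$, whose homology has the same dimension as $\HFL(L)$ in Alexander grading $\xi+\xi_0$. Here $\xi_0$ is independent of $\xi$.
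\end{proposition}

\begin{proof}
We first associate a sutured contact manifold to any admissible flow on any $M$. Since $H_2(M)$ is generated by boundary tori, the contraction of the volume form with the flow is an exact form $d\beta$. For small $\epsilon$ the form $\theta+\epsilon\beta$ is contact, and its Reeb flow is a reparametrization of the given one. We take it to be translation invariant near $\partial M$.

Trim a thin collar from each $T$ and attach $S^1\times Q$, where $S^1$ is the direction of $h_T$ and $Q$ is a large square with a hole. Extend the form as an $S^1$-invariant contact form $H\,dt+\beta_0$ adapted to the sutures, where $H$ is a coordinate function near the sides of the square and has a single critical point, a saddle. The Reeb flow covers the Hamiltonian flow of $H$. The new closed orbits are thus a hyperbolic orbit $h_T$ over the saddle, and orbits over closed level curves. The latter are as long as we please if $H$ is nearly constant on the annulus filled by those curves. Compare~\cite[Section 10.3]{CGH0}. Let $C(\xi)$ be the sutured embedded contact homology (ECH) complex.

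Colin-Ghiggini-Honda~\cite{CGH} prove that sutured ECH is isomorphic to the sutured Floer homology of the orientation-reversed manifold. They attach product $1$-handles to connect the suture and embed the result in a closed manifold, using a diffeomorphism $R_+\to R_-$. Their isomorphism respects the splitting by $H_1(M)$ modulo the classes that die in the closed manifold. For $X(L)$, use the identity on the handles and identify the two annuli in each boundary torus. The classes that die are then spanned by one longitude for each component. By composing with Dehn twists we can make the framings of these longitudes arbitrarily large. Both groups are finite-dimensional, so for large framings no two of the classes supporting them are identified. This gives the graded statement.
\end{proof}

We will need only one fact about the differential.

\begin{proposition}\label{rigid}
In the setting of Proposition~\ref{ech}, let $N\subset X(L)$ be a connected submanifold bounded by invariant tori, near which the flow is linear with strictly monotone slope. Let $u\colon N\to S^1$ be a fibration transverse to the flow. Suppose that the return map has no fixed points on the boundary and that the differential of its fixed point Floer complex vanishes. Let $\delta,\delta'$ be orbits in $N$ of $u$-degree one which are homologous in $N$, and let $\alpha$ be an orbit set outside $N$. Then the coefficient of $\delta'\alpha$ in $\partial(\delta\alpha)$ is zero.
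\end{proposition}

\begin{proof}
Move the boundary tori of $N$ slightly so that their slopes are rational, with very long orbits. Just inside each of them is an invariant torus $T$ of irrational slope. A holomorphic curve from $\delta\alpha$ to $\delta'\alpha$ meets $\mathbb{R}\times T$ in a cycle which is null-homologous on both sides of $T$ in $S^3$, hence in $T$. By the Blocking Lemma~\cite[Lemma 5.2.3]{CGH0} the curve misses $\mathbb{R}\times T$. Its part outside $N$ has zero action and so consists of trivial cylinders.

The same confinement holds in the sutured contact manifold associated to $N$. The coefficient in question is therefore a coefficient of the differential of that manifold, in the class $[\delta]$. The generators in this class are fixed points of the return map. By the invariance of sutured ECH~\cite[Theorem 10.2.2]{CGH0} we may compute its homology after deforming $\theta$ linearly to $du$ and making $\epsilon$ small. The complex is then the fixed point Floer complex~\cite[Section 3.6]{CGH1}. So the dimension of the homology equals the number of generators, and the original differential vanishes as well.
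\end{proof}

Our flows will be suspensions of surface homeomorphisms in Nielsen-Thurston form: periodic and pseudo-Anosov pieces, joined to each other and to the boundary by monotone twists. Cotton-Clay~\cite[Section 4]{CC1} smooths and perturbs such a map to an area-preserving diffeomorphism with non-degenerate fixed points. He shows that its Floer complex is a direct sum of Morse complexes of subsurfaces and of complexes supported in a single parity. We take the Morse functions to be perfect, as in~\cite[Section 4]{CC2}, so that the differential vanishes. We also take the perturbation so small that every closed orbit below our length bound is homologous to a multiple of a nearby unperturbed closed orbit. We perturb circle actions and rational invariant tori in the same way, without further comment.

The Thurston norm is additive along incompressible tori~\cite{EN}. So if it is linear on a segment of cohomology classes, it is linear on that segment in each geometric piece, the summands being convex. We combine this with Fried's duality between a fibered cone and the homology directions of its pseudo-Anosov flow~\cite{Fried1}, and with the evident analogue for Seifert pieces. The result is:
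\begin{itemize}
\item[(F)] Suppose $\psi_0$ is positive on the suspension flow of a Nielsen-Thurston representative, without its boundary twists, and the norm is linear on the segment from $\psi_0$ to $\psi$. Then $\psi$ is non-negative on the closed orbits. If $\psi$ is also a fibered class, it is positive on all homology directions.
\end{itemize}

\subsection*{Transverse foliations}
We use the following case of~\cite[Theorems A and B]{CG}. A set of capped one-periodic orbits is \emph{unlinked} if the graphs of the capping disks can be chosen disjoint.

\begin{theorem}[Connery-Grigg]\label{cg}
Consider the suspension flow on $S^1\times S^2$ of a non-degenerate Hamiltonian isotopy. Any unlinked set of capped one-periodic orbits with Conley-Zehnder indices in $\{-1,0,1\}$ extends to a set $Z$ of the same kind with the following property. After a fiber-preserving isotopy of the product structure, there is a Morse function with a gradient field on $S^2$ such that:
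\begin{enumerate}
\item the orbits in $Z$ are the circles over the critical points;
\item the flow is positively transverse to the cylinders over the gradient lines.
\end{enumerate}
These cylinders, the \emph{leaves}, are compatible with the cappings.
\end{theorem}

\subsection*{Resolutions}
Let $L=A\cup K$ be an algebraic link, where $A$ is a smooth branch and $K=K_1\cup\dots\cup K_r$. We use the same letter for a branch and its knot. Write $\ell_A,\ell_j$ for the linking numbers with $A,K_j$, and $\mu_j$ for the meridian of $K_j$.

A \emph{stage} is a finite, possibly empty, sequence of blow-ups at points over the origin on the strict transform of $K$. The total transform of $A$ is a normal crossing divisor whose dual graph is a tree, which we root at $A$. The plumbing description~\cite{EN} decomposes $X(A)$ into a piece $\Sigma_E\times S^1$ for each exceptional curve $E$, and a number of \emph{regions}. We write $f_E$ for the fiber of $\Sigma_E\times S^1$, and $f_A$ for the meridian of $A$. A region $R$ is a small sphere about a point $P$ with a neighborhood of the divisor removed. There are two kinds.
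\begin{itemize}
\item A \emph{corner} $R\cong T^2\times I$, where $P$ lies on two curves $E_0=\{x=0\}$ and $E_1=\{y=0\}$, with $E_0$ nearer the root. The corresponding boundary tori are called \emph{outer} and \emph{inner}.
\item A \emph{tube} $R\cong S^1\times D^2$, where $P$ lies on $K$ and on only one curve $E_0=\{x=0\}$. We take $y$ generic, and call the boundary outer.
\end{itemize}
Let $J$ index the components of $K$ in $R$. Let $u$, $v$ and $\varphi_j$ denote the linking numbers \emph{in the small sphere} with $\{x=0\}$, $\{y=0\}$ and $K_j$. The classes $u,v$ are a basis for $H^1$ of a corner, and $u$ generates $H^1$ of a tube. On a boundary torus $(u,v)$ are coordinates in which $f_0:=f_{E_0}=(1,0)$ and $f_1:=f_{E_1}=(0,1)$. Put $u_j=u(K_j)$ and $v_j=v(K_j)$, so that $b_j=\min(u_j,v_j)$ is the multiplicity of $K_j$ at $P$. Then
\begin{equation}\label{boundary}
\varphi_j(u,v)=vu_j\ \text{ on the outer torus},\qquad \varphi_j(u,v)=uv_j\ \text{ on the inner torus}.
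\end{equation}
The difference $\ell_j-\varphi_j$ is pulled back from $H^1(R)$. We call $o\in J$ \emph{outermost} if $v_o/u_o$ is minimal. A tube containing just one component, with $u_j=1$, is \emph{finished}.

The inner torus of a corner $R$ bounds a solid torus on the side away from $R$. If this contains no component of $K$ we call it a \emph{dead end}, denote its core by $\eta$, and let $\widehat R$ be its union with $R$. In all other cases $\widehat R=R$.

Partition $J$ according to tangent direction at $P$. This gives the set $J_0$ where $v_j<u_j$, the set $J_1$ where $v_j>u_j$ (empty for a tube), and $m\geq0$ further non-empty sets which we call \emph{free directions}. Put $k=m+2$ for a corner and $k=m+1$ for a tube. Blowing up $P$ decomposes $R$ into:
\begin{itemize}
\item $\Sigma_E\times S^1$, where $\Sigma_E$ is a sphere with $k$ holes and the fiber has class $z=(1,1)$;
\item a corner $R_0$ along the outer torus, containing the components in $J_0$;
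\item if $R$ is a corner, a corner $R_1$ along the inner torus, containing those in $J_1$;
\item a tube for each free direction.
\end{itemize}

Finally, for exceptional curves $E,F$ and a component $B$ of $L$ we have
\begin{equation}\label{ultra}
\lk(f_E,f_F)\,\lk(f_E,B)\leq \lk(f_E,f_E)\,\lk(f_F,B),
\end{equation}
with equality exactly when $E$ lies on the path from $F$ to $B$ in the dual tree of a resolution~\cite{GGPR}. Here $\lk(f_E,f_E)$ is the linking number of two parallel fibers.

\section{The Alexander polynomial and linking numbers}\label{linking}

In this section we show that a link with the link Floer homology of an algebraic link has the same linking numbers, up to sign.

\begin{proposition}\label{lk}
Let $L$ be an algebraic link with $n\geq2$ components, and suppose $L'$ has the same multivariable Alexander polynomial. Then the linking numbers satisfy $l'_{ij}=\epsilon\, l_{ij}$ for a single sign $\epsilon$, and corresponding components have the same Alexander polynomial.
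\end{proposition}

\begin{proof}
We use the Torres formula~\cite{Torres} repeatedly. Setting every variable but $t_i$ to $1$ in $\Delta_{L'}$ gives $\Delta_{L'_i}(t_i)(t_i-1)^{-1}\prod_{s\neq i}(t_i^{l'_{is}}-1)$. The Alexander polynomial of a knot has no cyclotomic factor of prime power order. Hence:
\begin{itemize}
\item[$(*)$] for each $i$ and each prime, the multisets of valuations of $(l'_{is})_{s\neq i}$ and $(l_{is})_{s\neq i}$ agree.
\end{itemize}
This proves the proposition for $n=2$, and shows that in general the second claim follows from the first. Assume $n\geq3$.

Consider the subtree of the dual tree spanned by the $n$ branches. Call a vertex $N$ of valence at least three a \emph{fork}. Give it the weight $\nu(N)=\mathrm{valence}-2$ and the linear form $N(x)=\sum_i\lk(f_N,L_i)x_i$. By~\cite[Theorem 12.1]{EN}, the lowest order term of $\Delta_L$ in the variables $x_i=t_i-1$ is a non-zero multiple of $\Pi=\prod_N N(x)^{\nu(N)}$, which has degree $n-2$. By the Torres formula, $\sum_jl'_{sj}x_j$ divides $\Pi|_{x_s=0}$. It is therefore proportional to $N_s(x)|_{x_s=0}$ for some fork $N_s$. Likewise the restriction of $\Pi$ to the variables $x_i,x_j$ is proportional to $\prod_{s\neq i,j}(l'_{si}x_i+l'_{sj}x_j)$. By~\eqref{ultra}, the ratio of the coefficients of $x_i$ and $x_j$ in $N(x)$ is a strictly monotone function of the projection of $N$ to the path from $i$ to $j$. So the forks $N_s$ with $s\neq i,j$ have the same projections to this path as the forks counted with weights $\nu$.

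A segment between adjacent forks splits the branches into sets $I$ and $I'$, each of size at least two. The total weight on the $I$ side is $|I|-1$. Thus for all $i\in I$ and $j\in I'$, exactly $|I|-1$ of the $N_s$ with $s\neq i,j$ lie on the $I$ side. It follows that the side containing $N_s$ depends only on whether $s\in I$. Counting shows that either every $N_s$ lies on the same side as $s$, or every $N_s$ lies on the opposite side and $|I|=|I'|$.

If the first alternative holds for every segment, then $N_s$ is the fork adjacent to $s$. Each row of $l'$ is then proportional to the corresponding row of $l$. By symmetry the factor is the same for all rows, and by $(*)$ it is $\pm1$.

Suppose the second alternative holds for some segment. Any other segment splits the branches unequally, so satisfies the first alternative, and the two are incompatible. Hence there are just two forks, and $|I|=|I'|=d\geq2$. For $i,i'\in I$ and $j,j'\in I'$ we can write
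\[l_{ii'}=\alpha a_ia_{i'},\qquad l_{jj'}=\beta c_jc_{j'},\qquad l_{ij}=a_ic_j\]
with positive rational numbers and $\alpha\beta>1$. The two forks have coefficient vectors proportional to $(\alpha a;c)$ and $(a;\beta c)$. The symmetry of $l'$ then gives $l'=\lambda l$ between $I$ and $I'$, and $l'=\lambda'l$ within each, where $\lambda/\lambda'=\alpha\beta$. Choose a prime whose valuation $\mathrm{val}$ takes different values $e,e'$ on $\lambda,\lambda'$. By $(*)$ we have $de+(d-1)e'=0$, so both values are non-zero. Moreover, for $i\in I$,
\[(q^{e'}-1)\sum_{i'\neq i}q^{\mathrm{val}(\alpha a_{i'})}=(1-q^{e})\sum_jq^{\mathrm{val}(c_j)}\]
in $\Z[q^{\pm1}]$. The right side is independent of $i$, so all the $a_i$ have the same valuation. Similarly, so do all the $c_j$. Now the left side has coefficients $\pm(d-1)$ and the right side has coefficients $\pm d$, a contradiction.
\end{proof}

\section{Link Floer homology and algebraic links}\label{algebraic}

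In this section we deduce our main results from a statement about one blow-up.

\begin{theorem}\label{main}
Let $L$ be an algebraic link and let $L'$ be a link in $S^3$ with $\HFL(L')\cong\HFL(L)$. If either link has an unknotted component, then $L'$ is isotopic to $L$.
\end{theorem}

\begin{corollary}\label{braids}
Let $\beta$ be the braid traced by the roots of a reduced Weierstrass polynomial $f(x,y)$ as $x$ runs around a small circle. If the augmented closures of $\beta$ and $\beta'$ have isomorphic link Floer homology, with the gradings of the axes corresponding, then $\beta'$ is conjugate to $\beta$.
\end{corollary}

The induction keeps track of the following information. A link in a region $R$ is \emph{braided} with respect to a class in $H^1(R)$ if it is isotopic to a link positively transverse to the fibration of $R$ in that class.

\begin{definition}\label{follows}
Let $L=A\cup K$ be as in Section~\ref{background}. A link $L'=A'\cup K'$ \emph{follows} a stage if, after an orientation-preserving diffeomorphism of $S^3$ taking $A'$ to $A$:
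\begin{enumerate}
\item each $K_j'$ lies in the same region as $K_j$ and is homologous to it there;
\item the part of $K'$ in each region is braided with respect to $u$ and, if the region is a corner, also with respect to $v$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{step}
Suppose that $L'$ has the same linking numbers as $L$, and that $\HFL(L')$ and $\HFL(L)$ have the same dimension in each Alexander grading. Suppose that $L'$ follows a stage, and let $R$ be a non-empty region which is not a finished tube. Then $L'$ follows the stage obtained by blowing up the corresponding point.
\end{proposition}

The plan of the proof is as follows. We build a flow on $X(L')$ from the Nielsen-Thurston representatives of the braids in the regions. Link Floer homology shows that its orbits of class $z$ in $R$ link $K'$ as smooth branches through $P$ link $K$. These constraints force the transverse foliation of $R$ to contain a copy of $\Sigma_E\times S^1$ disjoint from $K'$. We first draw the consequences.

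\begin{proof}[Proof of Theorem~\ref{main}]
For knots this is unknot detection~\cite{OSgenus}. Otherwise, by Proposition~\ref{lk}, we may mirror $L'$ if necessary so that the linking numbers agree. If $L'$ has an unknotted component, the corresponding component of $L$ has trivial Alexander polynomial and so is a smooth branch. Thus in either case $L=A\cup K$ with $A$ smooth.

The two links have the same Thurston norm. In particular $\|\ell_A\|=n-1$ for $L'$, where $n=\lk(A,K)$. A norm-minimizing surface in this class with coherently oriented boundary has one boundary component on $A'$ and $n$ on $K'$, so it is planar. Hence $A'$ is unknotted, and $K'$ is a closed braid about $A'$ by~\cite[Proposition 1]{Martin}. That is, $L'$ follows the empty stage.

By Proposition~\ref{step}, $L'$ follows an embedded resolution of $L$. There every non-empty region is a finished tube, in which both $K_j$ and $K_j'$ are isotopic to the core. So the original link $L'$ is isotopic to $L$ or to its mirror. The generator of $\HFL(L)$ in top total Alexander grading has Maslov grading $0$~\cite{GN}. By the symmetries of link Floer homology~\cite{OSlink}, that of the mirror has Maslov grading equal to the first Betti number of the Milnor fiber, which is positive. This excludes the mirror.
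\end{proof}

\begin{proof}[Proof of Corollary~\ref{braids}]
The augmented closure of $\beta$ is the link of $xf(x,y)=0$, and its axis is the smooth branch $x=0$. Theorem~\ref{main} gives an isotopy of augmented closures respecting the axes, so the braids are conjugate.
\end{proof}

\section{Link Floer homology and closed orbits}\label{orbits}

For the rest of the paper $L'$ satisfies the hypotheses of Proposition~\ref{step}. We use the notation $\ell_j,\varphi_j,\mu_j$ for $L'$ as well as $L$. Note that the two links have the same Thurston norm.

We define a flow on $X(L')$. On each $\Sigma_E\times S^1$ use the circle action. On an empty corner use linear flows turning from $f_0$ to $f_1$, and on a finished tube use linear flows turning from $f_0$ to the positive meridian. In any other region $R$, suspend the Nielsen-Thurston representative of the monodromy of the fibration $u$ of $R-K'$. We call this the \emph{core flow}. Join it to $f_0$, to $f_1$ and to the meridians $\mu_j$ by collars of monotonically turning linear flows, with $u>0$ in their interiors.

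If $R$ is a corner then $u$ and $v$ are both fibered on $R-K'$, and
\[\|u+v\|\geq\sum_{j\in J}(u_j+v_j)=\|u\|+\|v\|.\]
By (F), both classes are positive on the core flow, and hence on the interiors of the collars.

\begin{lemma}\label{cone}
Let $R$ be a non-empty region other than a finished tube, let $o$ be outermost, and put $\kappa=\varphi_o-v_ou$. Then $\kappa\geq0$ on the closed orbits of the core flow. If $J_0=\emptyset$ and $\{o\}$ is a free direction with $u_o=1$, then $\kappa=0$ on these orbits.
\end{lemma}

\begin{proof}
The class $\kappa$ is the restriction of $\ell_o-t\ell_A$ for some $t$. For a tube this is clear. For a corner it holds because $\kappa$ vanishes on the inner torus, where $\ell_o$ and $\ell_A$ are proportional.

Consider first the graph manifold $\widehat R-K$. Its norm is a positive combination of the functions $|\psi(N)|$, where $N$ runs over the fibers of its Seifert pieces. Every branch of $K$ in $R$ has a Puiseux series $y(x)$ of order at least $v_o/u_o$, and so the same is true of branches representing the fibers $N$. Therefore $\varphi_o(N)\geq u(N)v_o$, that is, $\kappa(N)\geq0$. Under the additional hypothesis equality holds for all $N$. So the norm of $\widehat R-K$ is linear on a convex cone containing $\kappa$ and a neighborhood of $\ell_A$. Under the additional hypothesis this cone also contains $-\kappa$.

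Next let $\psi$ be in the span of $\ell_A$ and $\ell_o$. Cut $X(L)$ and $X(L')$ along the boundaries of the $\widehat S$, for all non-empty regions $S$. These tori are incompressible since all linking numbers are non-zero, and the pieces outside the $\widehat S$ are the same for the two links. If $S\neq R$, then $\psi$ vanishes on the meridians in $S$. Counting intersections with $K'$ shows that its norm on $\widehat S-K'$ is at least
\[\sum_{K_j\subset S}|\psi(K_j)|\qquad\text{or}\qquad\sum_{K_j\subset S}|\psi(K_j)|-|\psi(\text{core})|,\]
according as $\widehat S$ is $T^2\times I$ or a solid torus. On $\widehat S-K$ equality holds. Indeed $K\cap S$ lies in neighborhoods of linear curves on parallel tori, where it is braided, so annuli or disks can be chosen to meet each component coherently. Since the total norms agree,
\[\|\psi\|_{\widehat R-K'}\leq\|\psi\|_{\widehat R-K}.\]
For $\psi=\ell_A$ the lower bound applies to $R$ too, giving equality. A convex function which is bounded above by a linear function on a convex set, with equality at an interior point, equals that function. So the norm of $\widehat R-K'$ is linear on the segment from $\ell_A$ to $\kappa$, and in the second case also on the segment to $-\kappa$.

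If $\widehat R=R$, the lemma now follows from (F). Otherwise, note that the slope $(u,v)$ of the core flow on the inner torus has $u,v\geq1$. Both $f_0$ and $f_1$ wind positively around the dead end, so this slope winds at least twice. Filling in the dead end thus produces a periodic piece, or a pseudo-Anosov piece with at least two prongs at $\eta$. The filled flow is again the suspension of a Nielsen-Thurston representative, and (F) applies.
\end{proof}

By Lemma~\ref{cone} and~\eqref{boundary}, the slope of the core flow on the outer torus has $v>0$ in a tube as well. The class $\kappa$ remains non-negative in the inner collar and in the collars of $K'$, while $\varphi_o=vu_o$ in the outer collar. We conclude that every closed orbit $\delta$ in the interior of a non-empty region satisfies
\begin{equation}\label{positive}
u(\delta)\geq1,\qquad \varphi_o(\delta)\geq b_o,\qquad\text{and, in a corner,}\quad v(\delta)\geq1.
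\end{equation}
For small $\epsilon>0$ the class $\ell_A+\epsilon\sum\ell_j$ is positive on all homology directions. So it is represented by a closed form positive on the flow~\cite{Fried2}, and the perturbed flow is admissible.

We give $X(L)$ the flow made of circle actions and linear flows on the pieces of an embedded resolution. Its interior closed orbits are links of branches, and they also satisfy~\eqref{positive}. For both links, every orbit set has $\ell_A\geq0$, and those with $\ell_A=0$ are products of the meridional orbits $h_j$ of class $\mu_j$. Hence $0$ is the lexicographically least class supporting homology, and the shift $\xi_0$ in Proposition~\ref{ech} is the same for $L$ and $L'$.

Now fix the region $R$ of Proposition~\ref{step}. If $R$ has a dead end, we modify both flows there to be a rigid irrational rotation, whose slope $v/u$ on the inner torus is large and positive. The only closed orbit in the dead end is then $\eta$. Let $p\geq2$ be the winding number of $z$ in $\widehat R$.

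Let $\alpha_0$ be $f_0+f_1$ for a corner and $f_0$ for a tube. For $a\in\Z^J$ put
\[\xi(a)=[\alpha_0]+\sum_{j\in J}a_j\mu_j.\]
By~\eqref{boundary}, a curve $\delta$ of class $z$ in $R$ represents $\xi(\varphi(\delta))$, where $\varphi=(\varphi_j)_{j\in J}$. When there is a dead end, $\eta^p$ represents $\xi((v_j)_j)$, and we put $\varphi_j(\eta^p)=v_j$. Let $G$ be the set of closed orbits of class $z$ in the interior of $R$. Let $G^+$ be $G\cup\{\eta^p\}$ if there is a dead end, and $G$ otherwise. For $S\subset J$ write $h_S=\prod_{j\in S}h_j$, and write $\one_S$ for the indicator vector of $S$.

\begin{lemma}\label{generators}
Suppose that $a_j\geq2$ for some $j$. For either link, the orbit sets in the class $\xi(a)$ are the products $\delta h_S$ with $\delta\in G^+$ and $\varphi(\delta)+\one_S=a$.
\end{lemma}

\begin{proof}
Write an orbit set in this class as $\alpha h_S$, where $\alpha$ contains no $h_j$ with $j\in J$. Then $\alpha$ has the same linking numbers as $\alpha_0$ with all components outside $R$. By~\eqref{positive}, an orbit $\delta$ in the interior of $R$ has $\ell_A(\delta)\geq\ell_A(\alpha_0)$, with equality only if its class is $z$. So if $\alpha$ contains such an orbit then $\alpha\in G$. Suppose that $\alpha$ contains no such orbit and that $\alpha\neq\eta^p$. It suffices to prove $\ell_j(\alpha)\leq\ell_j(\alpha_0)$ for all $j\in J$, since this forces $a_j\leq1$.

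Let $\nu_i$ be the linking number with a copy of $f_i$ in the interior of $R$. Outside $R$ we have $\ell_j=u_j\nu_0+v_j\nu_1$ for a corner and $\ell_j=u_j\nu_0$ for a tube. Put $B_0=A$. If $R$ is a corner without a dead end, let $B_1$ be a component on its inner side which is outermost in its own region. Whenever $B_i$ is defined, put $c_i=\nu_i(f_i)/\ell_{B_i}(f_i)$. We claim that
\begin{equation}\label{outside}
\nu_i(\delta)\leq c_i\,\ell_{B_i}(\delta)
\end{equation}
for all closed orbits $\delta$ outside $R$. For fibers this is~\eqref{ultra}, and for meridians, or when $E_i=A$, it is trivial. An orbit in another region is homologous there to a non-negative combination of boundary fibers. By~\eqref{positive}, passing to this combination does not increase $\ell_{B_i}$, and the claim follows. Equality holds in~\eqref{outside} for the summands of $\alpha_0$, by the equality case of~\eqref{ultra}. If there is no dead end, we deduce that $\nu_i(\alpha)\leq\nu_i(\alpha_0)$, as required.

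If there is a dead end, write $\alpha=\eta^s\alpha'$ with $\alpha'$ outside $\widehat R$. We have $s<p$, so $\ell_A(\alpha')=(p-s)\ell_A(\eta)>0$. There is a class $\zeta=(u,v)$ on the outer torus with the same linking numbers as $\alpha'$ with $A$ and $\eta$, and hence with every curve inside $\widehat R$. On the outer torus $\nu_0-c_0\ell_A=v$. So~\eqref{outside} gives $v\leq0$, and then $\ell_A(\zeta)>0$ gives $u\geq1$. The class $\kappa_j=\varphi_j-v_ju$ is the restriction of a class $\ell_j-t\ell_A$ vanishing on $\eta$. Therefore
\[\kappa_j(\alpha)=\kappa_j(\zeta)=vu_j-uv_j\leq-v_j=\kappa_j(\alpha_0).\]
As $\ell_A(\alpha)=\ell_A(\alpha_0)$, this is the desired inequality.
\end{proof}

Put $w(\delta)=\varphi(\delta)-b$, where $b=(b_j)_{j\in J}$. Let $\mathcal W$ be the set of vectors $w(\delta)$ where $\delta$ is a smooth branch through $P$, transverse to the divisor and not contained in $K$. Include $w(\eta^p)$ in $\mathcal W$ if there is a dead end. By Noether's formula, $w_j(\delta)$ is the intersection number of $\delta$ and $K_j$ after blowing up $P$. So each such vector is non-negative, and its support is empty or a free direction. The vector $w(\eta^p)$ is non-negative with support $J_1$. For $L$, all vectors of elements of $G^+$ lie in $\mathcal W$.

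From now on $G$ refers to $L'$. Call $R$ \emph{special} if $J_0=\emptyset$ and every free direction consists of a single component with $u_j=1$.

\begin{proposition}\label{vectors}
Let $\delta\in G$.
\begin{enumerate}
\item $w(\delta)\geq0$.
\item The support of $w(\delta)$ is empty, a free direction, or $J_1$. It can be a non-empty $J_1$ only if $R$ has a dead end.
\item If $\varphi_j(\delta)\geq v_j$ for some $j\in J_1$, then $w(\delta)=w(\eta^p)$.
\item If $R$ is not special, at most $k$ elements of $G$ have $w=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $S\subset J$, write $w\preceq_Sw'$ if $w_j\leq w'_j$ for $j\in S$ and $w_j\geq w_j'$ for $j\notin S$. We claim:
\begin{itemize}
\item[$(\dagger)$] if $\varphi_j(\delta)\geq1$ for some $j\in S$, then $w(\delta)\preceq_Sw'$ for some $w'\in\mathcal W$.
\end{itemize}
All but finitely many elements of $G$ lie deep in the collar of a component $K_i'$ of class $z$. Since $L$ and $L'$ have the same linking numbers, the vectors of these orbits are realized by smooth branches having high contact with $K_i$, and so lie in $\mathcal W$.

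Suppose $(\dagger)$ fails. Then only finitely many vectors of $G^+$ are $\succeq_Sw(\delta)$, and $w(\eta^p)$ is not among them. Choose $\delta'\in G$ whose vector is maximal among these, and put $a=\varphi(\delta')+\one_S$. By Lemma~\ref{generators} and maximality, every generator of $C(\xi(a))$ has the form $\delta''h_S$, with $\delta''\in G$ and $\varphi(\delta'')=\varphi(\delta')$. Apply Proposition~\ref{rigid} with $N$ a truncation of $R-K'$. The differential vanishes, so the homology is non-zero. Hence the flow on $X(L)$ also has an orbit set in the class $\xi(a)$. By Lemma~\ref{generators} this orbit set is $\delta_0h_T$ with $w(\delta_0)\in\mathcal W$, and then $w(\delta_0)\succeq_Sw(\delta')$. This contradiction proves $(\dagger)$.

By~\eqref{positive} we have $w_o(\delta)\geq0$, and $(\dagger)$ with $S=\{o\}$ gives (1). If $w(\delta)\neq0$, take $S$ to be its support. We obtain $w'\in\mathcal W$ with the same support and $w'\geq w(\delta)$. This gives (2), and shows that $w(\delta)\leq w(\eta^p)$ when the support is $J_1$. For (3), take $S=\{j\}$. Then $w'$ must be $w(\eta^p)$, which gives the opposite inequality.

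For (4), we choose a test vector $a$. If some $b_j\geq2$, put $a=b$. Otherwise, as $R$ is not special, there is an index $i$ lying in $J_0$ or in a free direction with at least two elements, and we put $a=b+\one_{\{i\}}$. By (2), no element of $G^+$ has support $\{i\}$. In either case Lemma~\ref{generators} identifies the generators of $C(\xi(a))$, for each link, with the orbits counted by $G^+$ that have $w=0$. Let $g$ be the number of elements of $G$ with $w=0$.

For $L$, the orbits with $w=0$ in $R$ are fibers of $\Sigma_E\times S^1$. The linear flows turn in the same sense at all its boundary components. So we may perturb using a Morse function on $\Sigma_E$ with one maximum and $k-1$ saddles, which gives $k$ orbits. If $\eta^p$ is not among the generators, Proposition~\ref{rigid} gives $g=\dim H(C(\xi(a)))\leq k$.

It remains to treat the case that $R$ has a dead end and $J_1=\emptyset$. For $L$ we now extend the Seifert fibration of $\Sigma_E\times S^1$ over the dead end, with $\eta$ as an exceptional fiber, and put the maximum of the Morse function at the cone point. The generators are $\eta^p$ and $k-2$ saddles, so the homology has dimension at most $k-1$. For $L'$ there are $g+1$ generators, and every non-zero coefficient of the differential involves $\eta^p$. Since $\partial^2=0$, the differential has rank at most one. Hence $g-1\leq k-1$.
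\end{proof}

\section{Transverse foliations and the inductive step}\label{foliations}

In this section we prove Proposition~\ref{step}. We begin by closing up the flow on $R-K'$ to a flow on $S^1\times S^2$.

Truncate each collar at a torus of irrational slope close to the boundary. Fill in $K'$ with rigid rotations, so that $K'$ is a union of closed orbits. We truncate so close to $K'$ that its components have large rotation number. Trivialize the fibration $u$ so that the curves $S^1\times\{\mathrm{pt}\}$ have class $z$.

Cap the outer torus, whose slope $v/u$ now lies in $(0,1)$, by a rigid rotation about a point $\infty$. If $R$ is a corner, attach to the inner torus a collar in which the slope decreases to an irrational number in $(1,2)$, and cap it by a rigid rotation about a point $0$. This creates no orbits of class $z$. We obtain a Hamiltonian isotopy of $S^2$, which we may assume to be non-degenerate. The constant orbits $\infty$ and $0$ are unlinked, and each has rotation number in $(0,1)$ in its own chart. Apply Theorem~\ref{cg} to them, or to $\infty$ alone if $R$ is a tube.

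The remaining critical orbits are unlinked with $\infty$ and $0$, so they have class $z$. They are not components of $K'$, whose indices are too large, and so they belong to $G$. As the leaves are compatible with the cappings, the fibers of the new product structure still have class $z$ on $\partial R$. In accordance with~\eqref{boundary} we put $\varphi_j(\infty)=u_j$ and $\varphi_j(0)=v_j$. Thus $w(\infty)$ has support $J_0$ and $w(0)$ has support $J_1$.

All intersections of $K_j'$ with leaves are positive. We may therefore choose the sign of the Morse function so that, for every leaf,
\begin{equation}\label{leaf}
\varphi_j(\text{upper end})-\varphi_j(\text{lower end})=\#(K_j'\cap\text{leaf})\geq0.
\end{equation}
With this convention the maxima have rotation number in $(0,1)$ and the minima have rotation number in $(-1,0)$. In particular $\infty$ and $0$ are maxima.

We will use the standard fact that a set of critical points which is closed under descending gradient lines is the set of critical points in a sublevel set, after reordering the critical values.

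\begin{lemma}\label{twovalues}
Let $I\subset J$ be non-empty. Suppose that $(\varphi_j)_{j\in I}$ takes just two values on the critical points, one strictly greater than the other in every coordinate. Then there is an annulus in $S^2$, separating the two kinds of critical point and fibered by gradient arcs, such that the $K'_j$ with $j\in I$ lie over it. They are transverse to the leaves there.
\end{lemma}

\begin{proof}
Choose a level set $C$ separating the two kinds of critical point. By~\eqref{leaf}, each $K_j'$ with $j\in I$ meets precisely the leaves passing over $C$. Since $K_j'$ is connected, $C$ is a single circle. Flowing $C$ for a long time in both directions gives the annulus.
\end{proof}

\begin{lemma}\label{piece}
After a diffeomorphism of $R$ which is the identity on its boundary, $K'$ is disjoint from $\Sigma_E\times S^1$, and each $K_j'$ lies in the same new region as $K_j$. It is homologous to $K_j$ there, and the new regions are unions of fibers of class $z$ on which $K'$ is braided with respect to the old class $u$.
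\end{lemma}

\begin{proof}
Suppose first that $R$ is not special. Let $Z_0$ be the set of critical points with $w=0$, other than $\infty$ and $0$. By~\eqref{leaf} and Proposition~\ref{vectors}(1), it is closed under descending gradient lines. By Proposition~\ref{vectors}(2), every gradient line ending at $\infty$ begins in $Z_0$, so $Z_0\neq\emptyset$. Let $\Sigma$ be a sublevel set containing exactly the critical points in $Z_0$. By~\eqref{leaf}, $K'$ misses the leaves with both ends in $Z_0$. We may therefore shrink $\Sigma$ so that $K'$ misses $S^1\times\Sigma$.

The critical points in any one component of $S^2-\Sigma$ are connected by gradient lines, along which the support of $w$ increases. The possible non-empty supports are pairwise disjoint, so the support is constant on each component. The point $\infty$ is the only critical point in its component, and the same holds for $0$ if $J_1=\emptyset$. By~\eqref{leaf}, $K_j'$ lies over a component whose support contains $j$. It also meets every such component, since it crosses any leaf rising from $Z_0$ into it. As $K_j'$ is connected, there is only one such component.

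Thus $S^2-\Sigma$ has exactly $k$ components: one containing $\infty$, one containing $0$ if $R$ is a corner, and one for each free direction. By Alexander duality $b_1(\Sigma)=k-1$. The Morse inequalities and Proposition~\ref{vectors}(4) give
\[b_0(\Sigma)+b_1(\Sigma)\leq|Z_0|\leq k.\]
So $\Sigma$ is connected and its complementary components are disks. This is the required decomposition. The homology classes of the $K_j'$ in the new regions are inherited from $R$, except in the corner $R_0$ when $R$ is a tube. There $K_j'$ crosses each leaf $u_j-b_j$ times, so its class is $(u_j,b_j)$, as it should be.

Now suppose that $R$ is special. If there is no free direction then $J=J_1$, and we take $\Sigma_E\times S^1$ in a collar of the outer torus. Otherwise let $\{j\}$ be a free direction. The index $j$ is outermost, so by Lemma~\ref{cone} the class $\kappa=\varphi_j-u$ vanishes on the closed orbits of the core flow. It therefore vanishes identically on each pseudo-Anosov piece of $R-K'$, and on the fiber of each Seifert piece.

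On the other hand, $\kappa$ takes the value $\pm1$ on every simple closed curve in a page of $u$ that separates $K_j'$ from the outer boundary. So all the pieces between $K_j'$ and the outer torus are Seifert fibered, and their fibers match. They form a single piece. By~\eqref{boundary} its fiber has class $z$. Since $u(z)=1$, this piece is a product and $K_j'$ is parallel to its fiber. This holds for every free direction. If $R$ is a tube, the piece is all of $R-K'$. If $R$ is a corner, a vertical torus cutting off the outer torus and these components gives the required decomposition.
\end{proof}

We can now complete the induction.

\begin{proof}[Proof of Proposition~\ref{step}]
By Lemma~\ref{piece}, it remains to check condition (2) of Definition~\ref{follows} for the non-empty new corners. In terms of the old coordinates, the two classes to be checked are $u-v$ and $v$ for $R_0$, and $u$ and $v-u$ for $R_1$. Write $K'_{I}$ for the union of the $K_j'$ with $j\in I$.

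Suppose $J_0\neq\emptyset$. Then $R$ is not special, and $R_0$ lies over a disk whose only critical point is $\infty$. The leaves fiber $R_0$ by annuli of slope $z$ transverse to $K'_{J_0}$. This handles $u-v$. If $R$ is a corner, then $K'_{J_0}$ is braided with respect to $v$ by hypothesis, since $R_0$ differs from $R$ only by a collar disjoint from $K'_{J_0}$.

If $R$ is a tube, let $e$ be the orbit over a minimum in $\Sigma$, so that $R_0$ is the exterior of $e$ in $R$. Change the trivialization so that $S^1\times\{\mathrm{pt}\}$ has slope $f_0$. The rotation number of $e$ moves from $(-1,0)$ to $(0,1)$, and that of $\infty$ moves from $(0,1)$ to $(-1,0)$. So Theorem~\ref{cg} applies to the unlinked pair $\{e,\infty\}$. For the new foliation,~\eqref{leaf} holds with $\varphi(\infty)=0$. All the other critical orbits belong to $G$, so they have $\varphi_j=b_j>0$ for $j\in J_0$, by Proposition~\ref{vectors}. By Lemma~\ref{twovalues}, $K'_{J_0}$ is transverse to a fibration of the exterior of $e$ by annuli of slope $f_0$. That is, it is braided with respect to $v$.

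Finally suppose $J_1\neq\emptyset$. The class $u$ was dealt with in Lemma~\ref{piece}. For $v-u$ we return to the first foliation. We claim that on its critical points $(\varphi_j)_{j\in J_1}$ takes only the two values $(u_j)$ and $(v_j)$. If $R$ has no dead end, this follows from Proposition~\ref{vectors}(2).

If $R$ has a dead end, let $\delta\in G$ have support $J_1$, and let $o$ be outermost in $J_1$. The outer torus of $R_1$ is incompressible in $R-K'$. It is therefore isotopic to a boundary torus of a geometric piece, or is vertical in a Seifert piece, and we may take it to be invariant under the unperturbed flow. Curves of class $z$ on or outside this torus have $w_o=0$, so $\delta$ arises from an orbit inside $R_1$, away from its outer collar. The proof of Lemma~\ref{cone} applies to $R_1$. Indeed, it uses only the positions and homology classes provided by Lemma~\ref{piece}, together with the slope of the core flow on the inner torus, which is unchanged. The class $\kappa$ for $R_1$ is again $\varphi_o-v_ou$, since it is characterized by its values on the inner torus and on the meridians. Hence $\varphi_o(\delta)\geq v_o$, and Proposition~\ref{vectors}(3) gives $w(\delta)=w(\eta^p)$. This proves the claim.

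The points $\infty$ and $0$ realize the two different values. So Lemma~\ref{twovalues} shows that $K'_{J_1}$ is transverse to a fibration of $R$ by annuli of slope $z$. Since $R_1$ differs from $R$ only by a collar disjoint from $K'_{J_1}$, this link is braided in $R_1$ with respect to $v-u$.
\end{proof}

\end{document}
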